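\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{enumerate}
\usepackage[centering]{geometry}
\usepackage[most]{tcolorbox}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cp}{\operatorname{Cap}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the sets that a gaussian image can hit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the standard gaussian $N\times d$ matrix, let $A\subset S^{d-1}$, and let $S\subset\R^N$ be an arbitrary closed set. We show that
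\[
\cp_{cR}(S)-Ce^{-cR_*}\le \P(\Gamma A\cap S\neq\emptyset)\le \cp_{CR}(S)+Ce^{-R_*}.
\]
Here $R$ is the metric entropy of $A$ along dyadic scales, $R_*$ is its first nonzero value, $\cp_R$ is an explicit capacity, and $c,C$ are absolute constants. The estimate holds for every regular set $A$, in particular for every orbit of a compact group. For arbitrary $A$ a version holds with an additive polylogarithmic error in the entropy. Among the consequences are a converse to Gordon's escape theorem that requires no convexity, and the fact that the image of the discrete cube meets any given set of gaussian measure $e^{-cd}$ with high probability.
\end{abstract}

\maketitle

\section{Introduction}

Let $G_1,\dots,G_N$ be independent standard gaussian vectors in $\R^d$, let $\Gamma$ be the matrix that has them as rows, and fix $A\subset S^{d-1}$. A theorem on \emph{structure preservation} asserts that, for a typical sample, every vector in $\Gamma A$ has a certain property. The property may be that the Euclidean norm $|\Gamma x|$ is close to $\sqrt N$, or that some other norm of $\Gamma x$ is close to its mean, as in Dvoretzky's theorem. Bartl and Mendelson \cite{BM} pointed out that such conclusions reveal little about the location of $\Gamma x$, and proved a finer one: the monotone rearrangement of each $\Gamma x$ is close in $\ell_1$ to the vector of gaussian quantiles.

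Each of these theorems says that $\Gamma A$ misses one particular set, that of the vectors which fail the property. To understand all properties at once, one has to answer the following question:
\begin{center}
\emph{For which sets $S\subset\R^N$ is it likely that $\Gamma A\cap S\ne\emptyset$?}
\end{center}

There are two standard reasons why $\Gamma A$ may miss $S$. The first is the union bound: $S$ may have too small a measure. The second is Gordon's inequality \cite{Gordon}: $S$ may be farther from a typical gaussian vector than the gaussian width of $A$. The two can be combined, by applying the second to small pieces of $A$ and the first to the collection of pieces. Our main result is that, up to absolute constants, there are no other reasons. We assume nothing about the shape of $S$ or about the relation between $N$ and $d$.

We begin with two special cases. Throughout, $\gamma$ is the standard gaussian measure, and densities are taken with respect to $\gamma$.

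\begin{tcolorbox}
\begin{theorem}\label{thm:sep}
There are absolute constants $c,C>0$ such that the following holds. If $A\subset S^{d-1}$ contains $M$ points whose mutual distances exceed $1/2$, then for every $N$ and every closed set $S\subset\R^N$ with $\gamma(S)\ge M^{-c}$,
\[
\P(\Gamma A\cap S\neq\emptyset)\ge 1-CM^{-c}.
\]
\end{theorem}
\end{tcolorbox}

When $S$ is a half-space this is Sudakov's minoration at a constant scale. When $A=\{\pm d^{-1/2}\}^d$ it shows that the measure of $S$ alone decides the question: with high probability $\Gamma A$ meets $S$ if $\gamma(S)\ge e^{-cd}$, and, by the union bound, misses it if $\gamma(S)\le e^{-d}$.

For the sphere all scales matter. Call $S$ \emph{$k$-spread} if there are random vectors $Y,Y_1,Y_2,\dots$ such that $Y\in S$ and, for every $j\ge1$,
\[
|Y-Y_j|\le 2^{-j}\sqrt k\quad\text{and}\quad Y_j\text{ has a density that is at most } e^{kj}.
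\]
For $k=d$ these two quantities are essentially the width of a cap of radius $2^{-j}$ and the number of such caps needed to cover $S^{d-1}$.

\begin{tcolorbox}
\begin{theorem}\label{thm:sphere}
There are absolute constants $c,C>0$ such that for all $N,d$ and every closed set $S\subset\R^N$:
\begin{enumerate}[(i)]
\item If $S$ is $cd$-spread, then $\P(\Gamma S^{d-1}\cap S\ne\emptyset)\ge 1-Ce^{-cd}$.
\item If $\P(\Gamma S^{d-1}\cap S\ne\emptyset)\ge e^{-d}$, then $S$ is $Cd$-spread.
\end{enumerate}
\end{theorem}
\end{tcolorbox}

Thus every set has a critical dimension, the least $k$ for which it is $k$-spread. For example, let $m$ be the gaussian mean of a norm and take $S=\{y: |\|y\|-m|\ge\eps m\}$. Then Theorem \ref{thm:sphere} characterizes, up to absolute constants, the dimension in the randomized Dvoretzky theorem for every norm and every $\eps$. That dimension has been computed for particular norms, such as $\ell_\infty^N$ and $\ell_p^N$ \cite{Tik,PVZ}.

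Both results are instances of Theorem \ref{thm:main}, which estimates the hitting probability from both sides by a capacity.

\vskip0.3cm
The difficult direction is to show that $S$ \emph{is} hit, and the earlier results of that kind that we know of restrict the target. Gordon's inequality can be reversed by duality when the problem is convex \cite{Stojnic,TOH}. When $S$ is defined by one constraint per coordinate, the question is the perceptron problem. There the plain second moment method fails already for the cube and the positive orthant, a case treated by Kim and Roche \cite{KR} and Talagrand \cite{Tal99}; see \cite{BNSX,NS} for other constraints. Exact limiting formulas for the free energy on the cube and on the sphere were recently announced in \cite{OAI1,OAI2}, for potentials that are sums over the coordinates and for proportional $N$ and $d$. In that regime Montanari and Zhou \cite{MZ} gave inner and outer bounds on the possible empirical distributions of $\Gamma x$ for $x\in S^{d-1}$. Their outer bound is the closest precursor of our capacity, and we show in Appendix \ref{app} that it is also sufficient, up to a constant factor in $N/d$. Unlike those asymptotic formulas, our results do not give sharp constants.

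Estimating hitting probabilities by capacities is classical in fixed dimension and on trees \cite{Kho,Lyons}. What is new here is a capacity for which the constants do not depend on the dimensions. The form of the answer, a spread measure on the target, resembles the fractional Kahn--Kalai theorem \cite{FKNP}.

For the lower bound we look for a coupling in which $\Gamma$ is gaussian while $\Gamma x$ has a prescribed law for a random $x\in A$. Planting $x$ gives the second property and destroys the first. We reveal $\Gamma$ as a Brownian motion and add a drift that vanishes in the direction $x$ but cancels the planted drift on average over the posterior law of $x$. This can be done as long as the posterior is spread out, and an entropy inequality shows that it remains so. The construction uses F\"ollmer's drift \cite{Fol} and is in the spirit of Eldan's stochastic localization \cite{Eldan} and of the planting argument in \cite{MNSZ}.

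\section{A two-sided estimate on hitting probabilities}

A \emph{profile} is a nondecreasing sequence $R=(R_j)_{j\ge0}$ of nonnegative numbers with $\sum_j2^{-j}\sqrt{R_j}<\infty$. We write $R_*$ for its first positive term, and $R_*=\infty$ if there is none.

\begin{definition}
An \emph{$R$-path into $S$} is a sequence $(y_j)_{j\ge0}$ in $\R^N$ that converges to a point of $S$ and satisfies
\[
|y_j-y_{j-1}|\le 2^{-j}\sqrt{R_j}\quad\text{for } j\ge1.
\]
An \emph{$R$-flow into $S$} is a measure of total mass at most $1$ on such paths, under which the law of each $y_j$ is at most $e^{R_j}\gamma$. The \emph{capacity} $\cp_R(S)$ is the supremum of the masses of $R$-flows into $S$.
\end{definition}

The capacity increases with $R$. When $R_0=0$, a flow starts from a part of the gaussian measure and carries it to $S$, in steps that become shorter as the mass is allowed to concentrate.

Let $B(x,r)$ be the closed Euclidean ball, and let $\mathcal N(A,r)$ be the least number of such balls, centred in $A$, that cover $A$.

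\begin{definition}
A compact set $A\subset S^{d-1}$ is \emph{regular with profile $R$} if $R_0=0$ and there is a probability measure $\pi$ on $A$ such that, for all $j\ge0$ and $x\in A$,
\begin{equation}\label{eq:reg}
\pi(B(x,2^{-j}))\le e^{-R_j}\quad\text{and}\quad \mathcal N(A,5\cdot 2^{-j})\le e^{5R_j}.
\end{equation}
\end{definition}

The first condition implies that $R_j\le\log\mathcal N(A,2^{-j})$, so $R$ is essentially the metric entropy of $A$.

\begin{tcolorbox}
\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ for which the following holds. If $A\subset S^{d-1}$ is regular with profile $R$, then for every $N$ and every closed set $S\subset\R^N$,
\[
\cp_{cR}(S)-Ce^{-cR_*}\le \P(\Gamma A\cap S\neq\emptyset)\le \cp_{CR}(S)+Ce^{-R_*}.
\]
\end{theorem}
\end{tcolorbox}

\begin{remark}
Taking $S=\{\Phi\ge t\}$ gives two-sided bounds on the distribution of $\sup_{x\in A}\Phi(\Gamma x)$ for every continuous $\Phi$. The bounds depend on $A$ only through its entropy. For linear $\Phi$ that fact is the theorem of Dudley and Fernique on stationary processes (see \cite{TalBook}), and Theorem \ref{thm:main} may be viewed as its nonlinear version.
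\end{remark}

\subsection{On the regularity assumption}

Every orbit of a closed subgroup of $O(d)$ is regular. Indeed, let $\pi$ be the invariant measure, set $R_j=-\log\pi(B(x,2^{-j}))$ for $j\ge1$, and compare volumes to get $\mathcal N(A,2^{1-j})\le e^{R_j}$. For $d\ge2$ and $j\geq1$ this gives $R_j\sim dj$ for the sphere and $R_j\sim d$ for the cube.

A general set is a union of few regular ones.

\begin{tcolorbox}
\begin{theorem}\label{thm:general}
Let $A\subset S^{d-1}$ be a finite set whose points are more than $2^{1-J}$ apart, where $J\ge1$ is an integer. Let $b\ge 1+J\log(1+\log|A|)$ and $\ell=6bJ$. Then $A$ can be partitioned into at most $e^\ell$ regular sets whose profiles $R^{(i)}$ satisfy $R^{(i)}_*\ge b$. For every closed set $S\subset\R^N$:
\begin{enumerate}[(i)]
\item $\P(\Gamma A\cap S\ne\emptyset)\ge\max_i\cp_{cR^{(i)}}(S)-Ce^{-cb}$.
\item If $\P(\Gamma A\cap S\neq\emptyset)\ge e^{-\ell}$, then $\cp_{C(R^{(i)}+\ell)}(S)=1$ for some $i$.
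\end{enumerate}
\end{theorem}
\end{tcolorbox}

Replacing an arbitrary $A$ by a maximal $2^{1-J}$-separated subset moves $\Gamma A$ by at most $2^{1-J}\|\Gamma\|_{\rm op}$. So at accuracy $\eta\le 1/2$ the theorem applies to every set, with $\ell\lesssim\log^3(Nd/\eta)$. We have not removed this additive term.

Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and the other results are derived in Section \ref{sec:rest}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We write $|\cdot|$ also for the Hilbert--Schmidt norm, $b\otimes z$ for the matrix $bz^T$, $\KL$ for relative entropy, and $U^a$ for the closed $a$-neighbourhood of $U$.

\subsection{The upper bound}

We need two known facts. The first is Strassen's theorem \cite{Strassen}. If $\mu$ and $\mu'$ are finite measures of equal mass on $\R^N$, and $\mu(U)\le\mu'(U^a)+\eta$ for all closed $U$, then they have a coupling that gives mass at most $\eta$ to $\{|y-y'|>a\}$.

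The second is an observation of Schechtman \cite{Sch}: for unit vectors $x\neq x'$,
\begin{equation}\label{eq:sch}
\P(\Gamma x\in U,\ \Gamma x'\notin U^a)\le\exp\left(-\frac{a^2}{2|x-x'|^2}\right).
\end{equation}
Indeed, $\Gamma(x+x')$ and $\Gamma(x-x')$ are independent. Given the former, ${\rm dist}(\Gamma x',U)-{\rm dist}(\Gamma x,U)$ is an odd, $|x-x'|$-Lipschitz function of a standard gaussian vector, and gaussian concentration applies.

\begin{lemma}\label{lem:upper}
Let $R$ be a profile with $R_0=0$, and let $A\subset S^{d-1}$ be a compact set with $\mathcal N(A,5\cdot2^{-j})\le e^{5R_j}$ for all $j$. Put $p=\P(\Gamma A\cap S\neq\emptyset)$.
\begin{enumerate}[(i)]
\item If $R_*\ge1$, there is a $10^4R$-flow into $S$ of mass at least $p-2e^{-R_*}$.
\item If $p\ge e^{-t}$ for some $t\ge1$, there is a $C(R+t)$-flow into $S$ of mass $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n_j=\lceil R_j\rceil\le 2R_j$. For each value $n$ of this sequence choose a subset of $A$ of cardinality at most $e^{5n}$ that is a $5\cdot2^{-j}$-net for every $j$ with $n_j=n$. (If there are infinitely many such $j$, then $A$ itself will do.) On the event $\{\Gamma A\cap S\neq\emptyset\}$ select, measurably, a point $x\in A$ with $\Gamma x\in S$. Let $x_j$ be the nearest point to $x$ in the net corresponding to $n_j$, and let $\mu_j$ be the law of $\Gamma x_j$ restricted to that event. Then $\mu_j\le e^{5n_j}\gamma$ and $|x_j-x_{j-1}|\le15\cdot2^{-j}$.

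If $n_j=n_{j-1}$ then $\mu_j=\mu_{j-1}$. Otherwise set $a_j=100\cdot 2^{-j}\sqrt{R_j}$. By \eqref{eq:sch} and the union bound over at most $e^{10n_j}$ pairs,
\[
\mu_{j-1}(U)\le\mu_j(U^{a_j})+\exp(10n_j-10^4R_j/450)\le \mu_j(U^{a_j})+e^{-n_j}.
\]
Couple consecutive measures by Strassen's theorem (by the identity when $n_j=n_{j-1}$), glue the couplings, and discard the paths that have a step longer than $a_j$. The discarded mass is at most $\sum_{n\ge R_*}e^{-n}\le2e^{-R_*}$. The remaining paths converge. Their limits lie in $S$, because $\mu_j$ converges weakly to a measure on $S$. This proves (i).

For (ii), apply (i) after adding $3t$ to $R_j$ for every $j\ge1$. The resulting flow has mass at least $e^{-2t}$, and it remains to normalize it.
\end{proof}

Part (i) is the upper bound in Theorem \ref{thm:main}, which is trivial when $R_*<1$.

\subsection{The heart of the proof}

From here on $\delta=2^{-20}$. The next theorem bounds the lower tail of a partition function. The second moment in its hypothesis may be exponentially large, and yet the conclusion applies to every event that is not exponentially small.

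Let $\pi$ be a probability measure with positive weights on a finite set $\mathcal X$. For each $w\in\mathcal X$ let $z_w$ be a unit vector and let $f_w\in L_2(\R^N,\gamma)$ be nonnegative, with $\sum_w\pi(w)\int f_w\,d\gamma=1$. For $B\subset\mathcal X$ set
\[
Z_B=\frac1{\pi(B)}\sum_{w\in B}\pi(w)f_w(\Gamma z_w).
\]
Let $\mathcal B_1,\mathcal B_2,\dots$ be successively finer partitions of $\mathcal X$, eventually into singletons, such that $|z_w-z_{w'}|\le\delta^i$ whenever $w$ and $w'$ lie in the same cell of $\mathcal B_i$.

\begin{theorem}\label{thm:core}
Let $u\ge1$ and assume that
\begin{enumerate}[(a)]
\item $\pi(|\inr{z_w,\zeta}|\ge 1/20)\le \exp(-10^4u)$ for every unit vector $\zeta$;
\item $\sum_{B\in\mathcal B_i}\pi(B)\,\E Z_B^2\le\exp(u\delta^{1-i})$ for every $i\ge1$.
\end{enumerate}
Then every Borel set $E$ of matrices with $\gamma(E)\ge e^{-u}$ satisfies $\E\, Z_{\mathcal X}1_E(\Gamma)\ge e^{-22u}$.
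\end{theorem}

\begin{proof}
By approximation in $L_2$ we may assume that each $f_w$ is smooth, positive, and constant outside a compact set, at the price of replacing $u$ by $2u$ in (b). Approximating $1_E/\gamma(E)$, choose a probability density $h$ of the same kind with $h\le2e^u$ and $\int_{E^c}h\,d\gamma\le1/10$.

\vspace{0.5em}
\noindent\emph{Step 1 (the coupling).}
Let $(\Gamma_t)_{t\le1}$ be a matrix Brownian motion with law $\mathbb W$ and filtration $(\mathcal F_t)$. The martingales $F_t(w)=\E[f_w(\Gamma_1z_w)|\mathcal F_t]$ and $h_t=\E[h(\Gamma_1)|\mathcal F_t]$ satisfy
\[
dF_t(w)=F_t(w)\inr{b_t(w)\otimes z_w,d\Gamma_t},\qquad dh_t=h_t\inr{W_t,d\Gamma_t},
\]
for bounded adapted processes $b_t(w)$ and $W_t$. Define $L_t(w)$ by $L_0(w)=F_0(w)$ and
\[
dL_t(w)=L_t(w)\inr{D_t(w),d\Gamma_t},\qquad D_t(w)=b_t(w)\otimes z_w+H_t(\Id-z_w\otimes z_w).
\]
Here $\pi_t$ is the probability measure proportional to $\pi(w)L_t(w)$, and
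\begin{gather*}
V_t=\sum_w\pi_t(w)\,b_t(w)\otimes z_w,\qquad M_t=\sum_w\pi_t(w)\,z_w\otimes z_w,\\
T=1\wedge\inf\{t:\|M_t\|_{\rm op}\ge 1/50\},\qquad H_t=1_{\{t<T\}}(W_t-V_t)(\Id-M_t)^{-1}.
\end{gather*}
Before $T$ the equation for $(\log L_t(w))_w$ has bounded Lipschitz coefficients, and after $T$ its coefficients do not depend on the solution. So it has a unique strong solution, and each $L_t(w)$ is a positive martingale.

Let $P$ and $Q$ be the probability measures on pairs $(w,(\Gamma_t))$ with densities $F_1(w)$ and $L_1(w)$ with respect to $\pi\otimes\mathbb W$. We have to show that $P(\Gamma_1\in E)\ge e^{-22u}$. Under $Q$, the law of $w$ given $\mathcal F_t$ is $\pi_t$, and given $w$ the process $\Gamma_t$ has drift $D_t(w)$.

The choice of $H_t$ ensures that, for $t<T$,
\[
\sum_w\pi_t(w)D_t(w)=V_t+H_t(\Id-M_t)=W_t .
\]
Hence $\sum_w\pi(w)L_t(w)=h_t$ for $t\le T$, and $Q$ agrees with $h(\Gamma_1)\mathbb W$ on $\mathcal F_T$. Set $\|X\|^2=\E_Q\int_0^T|X_t|^2dt$ and $\kappa=\KL(Q\|P)<\infty$. By Girsanov's theorem,
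\begin{equation}\label{eq:girs}
2\kappa\le\|H\|^2\qquad\text{and}\qquad\|W\|^2\le2\int h\log h\,d\gamma\le4u.
\end{equation}

\vspace{0.5em}
\noindent\emph{Step 2 (the information on the cells).}
Let $B_i$ be the cell of $\mathcal B_i$ that contains $w$, let $L_t(B)$ be the $\pi$-average of $L_t$ over $B$, and put
\[
I_i=\E_Q\log L_1(B_i),\qquad D^i_t=\E_Q[D_t(w)\,|\,B_i,\mathcal F_t].
\]
Thus $I_i$ is the relative entropy of the law of $(B_i,(\Gamma_t))$ under $Q$ with respect to its law under $\pi\otimes\mathbb W$. By It\^o's formula, $I_i=\E_Q\log L_0(B_i)+\frac12\E_Q\int_0^1|D_t^i|^2dt$. The first term is itself a relative entropy, so $\|D^i\|^2\le2I_i$.

Let $Z_B$ be evaluated at $\Gamma_1$. By data processing, $\E_Q\log(L_1(B_i)/Z_{B_i})\le\kappa$. By the variational formula for entropy, $\E_Q\log Z_{B_i}\le\kappa+\log\E_PZ_{B_i}$, and $\E_PZ_{B_i}$ is the sum in (b). Therefore
\begin{equation}\label{eq:info}
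\tfrac12\|D^i\|^2\le I_i\le 2\kappa+2u\delta^{1-i}.
\end{equation}

\vspace{0.5em}
\noindent\emph{Step 3 (the correction is small).}
Since $D_t(w)z_w=b_t(w)$, we have $V_t=\E_Q[D_t(w)(z_w\otimes z_w)|\mathcal F_t]$. Insert the finite sum $D=D^1+\sum_{i\ge1}(D^{i+1}-D^i)$. For $t<T$ and any matrix $U$,
\[
\E_Q\big[\inr{D^1_tz_w,Uz_w}\,\big|\,\mathcal F_t\big]\le \E_Q\big[|D_t^1|^2\,\big|\,\mathcal F_t\big]^{1/2}\,\|M_t\|_{\rm op}^{1/2}\,|U|,
\]
so the first term contributes at most $\frac17\|D^1\|$ to $\|V\|$. The difference $D_t^{i+1}-D_t^i$ has mean zero given $B_i$ and $\mathcal F_t$. In the corresponding term we may therefore replace $z_w\otimes z_w$ by $z_w\otimes z_w-z'\otimes z'$, where $z'$ is the vector of a fixed element of $B_i$. This matrix has operator norm at most $\delta^i$. With \eqref{eq:info},
\[
\|V\|\le\tfrac17\|D^1\|+\sum_{i\ge1}\delta^i\|D^{i+1}\|\le0.3\sqrt{2\kappa}+0.9\sqrt u.
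\]
By \eqref{eq:girs}, $\sqrt{2\kappa}\le\frac{50}{49}(2\sqrt u+\|V\|)$. Together these give $\kappa\le10u$ and $I_1\le22u$.

\vspace{0.5em}
\noindent\emph{Step 4 (the construction rarely stops).}
We use the standard inequality
\begin{equation}\label{eq:event}
\KL(\mu\|\nu)\ge\mu(U)\log(1/\nu(U))-\log2 .
\end{equation}
On $\{T<1\}$ let $\zeta$ be a top unit eigenvector of $M_T$. Then $\pi_T(|\inr{z_w,\zeta}|\ge1/10)\ge1/100$. By (a), the union of the cells of $\mathcal B_1$ that meet this set has $\pi$-measure at most $\exp(-10^4u)$. So the relative entropy of $\pi_T$ with respect to $\pi$ on the partition $\mathcal B_1$ is at least $100u-1$. By the chain rule and data processing, its $Q$-expectation is at most $I_1$. Hence $Q(T<1)\le 22u/(100u-1)\le1/4$.

Since $Q=h(\Gamma_1)\mathbb W$ on $\mathcal F_T$, we also have $Q(T=1,\Gamma_1\notin E)\le1/10$. Thus $Q(\Gamma_1\in E)\ge1/2$, and \eqref{eq:event} gives $-\log P(\Gamma_1\in E)\le2(\kappa+\log2)\le22u$.
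\end{proof}

\subsection{Setting up the tree}

We turn to the lower bound in Theorem \ref{thm:main}. Fix the constants
\[
\eps=\frac1{240},\qquad\Lambda=10^3,\qquad\beta=\frac{1}{8\log(20/\delta)},\qquad\theta=\frac{\beta\eps^2}{32\cdot10^4}.
\]
The constant $c$ is chosen last, and the constants $C,C_1,C_2$ in the argument do not depend on it. If $R_*=\infty$ then $A$ is a point and there is nothing to prove. We may also assume that $R_*$ exceeds a suitable absolute constant; in particular $\theta R_*\ge1$.

Set $k_i=R_{20i}$ for $i\ge0$ and $k_i=0$ for $i<0$. By \eqref{eq:reg}, for $i\geq0$,
\begin{equation}\label{eq:reg2}
\pi(A')\le e^{-k_i}\ \text{ if }\ {\rm diam}(A')\le\delta^i,\qquad\text{and}\qquad\mathcal N(A,5\delta^i)\le e^{5k_i}.
\end{equation}

Fix $J$ with $k_J>0$, and call $i<J$ a \emph{jump} if $k_{i+1}>\Lambda k_i$. The last index at which $k_i=0$ is a jump. Start from $J+2$, and repeatedly pass to the largest jump that is smaller by at least $3$, for as long as there is one. This produces $j_0<\dots<j_{s_1}=J+2$. Put $K_s=k_{j_s+1}$ for $s<s_1$, and $K_{s_1}=\infty$. Then
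\begin{equation}\label{eq:jumps}
k_{j_0-2}=0,\qquad K_s>\Lambda k_{j_s},\qquad k_{i+1}\le\Lambda k_i\ \text{ for } j_s<i\le j_{s+1}-3 .
\end{equation}
In particular $K_0\ge R_*$ and $K_{s+1}\ge\Lambda K_s$.

We construct a finite tree of depth $s_1$. A node $v$ at depth $s$ carries a set $A_v\subset A$ that lies in a ball of radius $5\delta^{j_s}$ centred in $A$, and satisfies $\pi(A_v)\ge\exp(-7k_{j_s})$. A root exists by \eqref{eq:reg2}. Given $v$ at depth $s<s_1$, write $j=j_s$ and $K=K_s$, so that $\pi(A_v)\ge e^{-K/8}$.

For a unit vector $o\in\R^{d+1}$ and $0<r\le1$, consider the cap
\[
\mathcal C(o,r)=\{a\in S^{d}:\inr{a,o}\ge\sqrt{1-r^2}\},
\]
which has diameter at most $2r$. The set $A_v$ lies in a cap with $r=r_0=\min\{1,5\delta^j\}$; when $j=0$, take $o\perp\R^d$. Choose $o$ and $r\in[\delta^{j+1}/4,r_0]$ that maximize the upper semicontinuous function
\[
r^{-\beta K}\pi(A_v\cap\mathcal C(o,r)),
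\]
and set $A_v^*=A_v\cap\mathcal C(o,r)$. By the choice of $\beta$ we have $\pi(A_v^*)\ge e^{-K/4}$, and so $r>\delta^{j+1}/2$ by \eqref{eq:reg2}. By maximality,
\begin{equation}\label{eq:max}
\pi(A_v\cap\mathcal C(o',tr))\le t^{\beta K}\pi(A_v^*)\qquad\text{for all } o' \text{ and } 1/2\le t\le1.
\end{equation}

Use \eqref{eq:reg2} to split $A_v^*\setminus\mathcal C(o,r/2)$ into at most $\exp(5k_{j_{s+1}})$ sets, each contained in a ball of radius $5\delta^{j_{s+1}}$ centred in $A$. Those of measure at least $\exp(-7k_{j_{s+1}})$ are the sets $A_w$ of the children $w$ of $v$. The part of $A_v^*$ that is not used has measure at most $2^{-\beta K}\pi(A_v^*)+e^{-2K}\le\pi(A_v^*)/2$. Hence the probability measure $\pi_v$ on the children that is proportional to $\pi(A_w)$ satisfies
\begin{equation}\label{eq:piv}
\pi_v(w)\le2\pi(A_w)/\pi(A_v^*).
\end{equation}

Finally, add new orthonormal coordinate vectors $\xi_0,\dots,\xi_{s_1-1}$ to $\R^{d+1}$, and extend $\Gamma$ by independent gaussian columns. The \emph{centre} of $v$ is the unit vector
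\[
x_v=\sqrt{1-\eps^2r^2}\,o+\eps r\,\xi_s .
\]
The centre of a leaf $v$ is any point of $A_v$. In both cases $A_v\subset B(x_v,20\delta^{j_s})$. For a child $w$ of $v$ write
\[
x_w=\alpha_wx_v+\sigma_wz_w,\qquad z_w\perp x_v,\quad|z_w|=1,\quad\sigma_w\ge0 .
\]
Set $n=j_{s+1}-j-2\ge1$ and $\kappa_l=k_{j+l}$. Thus $\kappa_1=K$, and $\kappa_{l+1}\le\Lambda\kappa_l$ for $1\le l<n$.

\begin{lemma}\label{lem:geom}
We have $\sigma_w\ge\delta^{j+1}/8$, and for every unit vector $\zeta$:
\begin{enumerate}[(i)]
\item $\pi_v(|\inr{z_w,\zeta}|\ge1/20)\le\exp(-8\cdot10^4\,\theta K)$.
\item $\pi_v(|z_w-\zeta|\le\delta^{l+1})\le2e^{-\kappa_l/2}$ for $1\le l\le n$.
\item For $3\le l\le n$, the children of $v$ can be split into at most $e^{5\kappa_l}$ groups, in each of which $|z_w-z_{w'}|\le\delta^{l-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\in A_w$ and $a^\perp=a-\inr{a,o}o$, so that $r/2\le|a^\perp|\le r$. We have $|x_w-a|\le20\delta^{j+3}\le\eps r$ and $\|x_v\otimes x_v-o\otimes o\|_{\rm op}=\eps r$. Hence
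\[
|\sigma_wz_w-a^\perp|\le2\eps r,\qquad r/4\le\sigma_w\le2r,\qquad\alpha_w\ge-\eps,
\]
and the first claim follows.

(i) If $|\inr{z_w,\zeta}|\ge1/20=12\eps$, then $|\inr{a,\zeta'}|\ge\eps r$ for all $a\in A_w$, where $\zeta'$ is the normalized projection of $\zeta$ onto $\R^{d+1}\cap o^\perp$. A point of $\mathcal C(o,r)$ with $\pm\inr{a,\zeta'}\ge\eps r$ lies in $\mathcal C(o',r\sqrt{1-\eps^2})$, where $o'$ is proportional to $\sqrt{1-r^2}\,o\pm\eps r\zeta'$. By \eqref{eq:max} and \eqref{eq:piv} the probability in question is at most $4(1-\eps^2)^{\beta K/2}\le e^{-\beta\eps^2K/4}$.

(ii) Write $\alpha_w=\cos\phi_w$ and $\sigma_w=\sin\phi_w$ with $0<\phi_w<2$. Since $x_w\perp\xi_s$, we have $\cot\phi_w=-\inr{z_w,\xi_s}/(\eps r)$. Therefore
\[
|\phi_w-\phi_{w'}|\le3|\sin(\phi_w-\phi_{w'})|=3\sigma_w\sigma_{w'}|\cot\phi_w-\cot\phi_{w'}|\le \frac{12r}{\eps}|z_w-z_{w'}|,
\]
and $|x_w-x_{w'}|\le|\phi_w-\phi_{w'}|+\sigma_w|z_w-z_{w'}|\le3000\,r|z_w-z_{w'}|$. So the union of the sets $A_w$ with $|z_w-\zeta|\le\delta^{l+1}$ has diameter at most $30000\,\delta^{j+l+1}+40\delta^{j+l+2}\le\delta^{j+l}$. Now apply \eqref{eq:reg2} and \eqref{eq:piv}.

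(iii) Pick a point in each $A_w$, and group the children according to a cover of $A$ by at most $e^{5\kappa_l}$ balls of radius $5\delta^{j+l}$. Within a group $|x_w-x_{w'}|\le11\delta^{j+l}$, and $|z_w-z_{w'}|\le2|x_w-x_{w'}|/\sigma_w\le\delta^{l-2}$.
\end{proof}

\subsection{Carrying a flow down the tree}

Fix a $cR$-flow into $S$ of mass $p$, and put $\bar y_i=y_{20i}$, with $\bar y_i=y_0$ for $i<0$. The law of $\bar y_i$ is at most $e^{ck_i}\gamma$, and $|\bar y_i-\bar y_{i-1}|\le\delta^{i-1}\sqrt{ck_i}$. Moreover $\bar y_J\in S^{\eta_J}$, where $\eta_J=\sum_{i>20J}2^{-i}\sqrt{cR_i}$.

Independently of the flow, let $v_0,\dots,v_{s_1}$ be the random walk down the tree with transition probabilities $\pi_v$, and let $g_0,g_1,\dots$ be independent standard gaussian vectors in $\R^N$. Denote the resulting measure, which has mass $p$, by $\mathbf P$. Set
\[
T_s(y)=\alpha_{v_{s+1}}y+\sigma_{v_{s+1}}g_s,\qquad Y_s=T_s\circ\dots\circ T_{s_1-1}(\bar y_{j_s-2}),
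\]
so that $Y_{s_1}=\bar y_J$. Given the walk, each $T_s$ is a $1$-Lipschitz random map that preserves $\gamma$.

Let $E$ be the set of matrices for which $\Gamma A\cap S^{\eta_J}=\emptyset$. Call $y\in\R^N$ a \emph{hole} for a node $v$ at depth $s$ if
\[
\P(\Gamma\in E\,|\,\Gamma x_v=y)\le e^{-\theta K_s}.
\]
The conditional probability is defined for every $y$, by writing $\Gamma=y\otimes x_v+\Gamma'$ with $\Gamma'$ gaussian on $x_v^\perp$. Since the centre of a leaf belongs to $A$, the point $Y_{s_1}$ is always a hole for $v_{s_1}$. The key fact is that the flow almost never moves from a point that is not a hole to one that is.

\begin{lemma}\label{lem:step}
If $c$ is a small enough absolute constant, then for every $s<s_1$,
\[
\mathbf P\big(Y_s\text{ is not a hole for }v_s,\ Y_{s+1}\text{ is a hole for }v_{s+1}\big)\le e^{-\theta K_s}.
\]
\end{lemma}

\begin{proof}
Condition the walk on $v_s=v$, and use the notation of Lemma \ref{lem:geom}.

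\vspace{0.5em}
\noindent\emph{Step 1 (the planted densities).}
Condition also on $v_{s+1}=w$, and write $\alpha=\alpha_w$, $\sigma=\sigma_w$. For $-2\le l\le n$ put
\[
U_l=T_{s+1}\circ\dots\circ T_{s_1-1}(\bar y_{j+l}),\qquad \hat U_l=(U_l-\alpha Y_s)/\sigma .
\]
Then $Y_{s+1}=U_n$ and $Y_s=\alpha U_{-2}+\sigma g_s$, where $g_s$ is independent of $(U_l)$. The law of $U_l$ is at most $e^{c\kappa_l}\gamma$, and $|U_l-U_{l-1}|\le\delta^{j+l-1}\sqrt{c\kappa_l}$. Since $\sigma\ge\delta^{j+1}/8$ and $\kappa_{l+1}\le\Lambda\kappa_l$, summing geometric series gives, for $1\le l\le n$,
\begin{equation}\label{eq:shifts}
|U_l-U_{-2}|\le C\sigma\sqrt{cK},\qquad|\hat U_n-\hat U_l|\le C\delta^l\sqrt{c\kappa_l}.
\end{equation}

Let $P_\tau\varphi(y,y')=\E\varphi(y,\tau y'+\sqrt{1-\tau^2}g)$ be the Ornstein--Uhlenbeck operator in the second variable. We claim that the law of $(Y_s,\hat U_n)$ has a density $f_w$, and that for $1\le l\le n$ and $0\le\tau\le1$,
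\begin{equation}\label{eq:smooth}
\|P_\tau f_w\|_{L_2}\le e^{Cc\kappa_l}\qquad\text{if } 1-\tau^2\ge\delta^{2l+4}/2\ \text{ or if } l=n.
\end{equation}
The tool is the gaussian case of Wang's Harnack inequality \cite{Wang}, which follows from a change of variables and the Cauchy--Schwarz inequality:
\begin{equation}\label{eq:harnack}
\E\varphi(g+\xi)\le e^{|\xi|^2/2}(\E\varphi^2(g))^{1/2}.
\end{equation}
Let $\varphi\ge0$ and $\psi=(P_\tau\varphi^2)^{1/2}$, so that $\|\psi\|_{L_2}=\|\varphi\|_{L_2}$. By \eqref{eq:harnack} and the second bound in \eqref{eq:shifts}, or by Jensen's inequality when $l=n$,
\[
P_\tau\varphi(Y_s,\hat U_n)\le e^{Cc\kappa_l}\psi(Y_s,\hat U_l).
\]
Next, with $\xi=\alpha(U_{-2}-U_l)/\sigma$,
\[
(Y_s,\hat U_l)=\big(\alpha U_l+\sigma(g_s+\xi),\ \sigma U_l-\alpha(g_s+\xi)\big),
\]
which is an orthogonal image of $(U_l,g_s+\xi)$. Apply \eqref{eq:harnack} to $g_s$, and then the Cauchy--Schwarz inequality and the bound on the law of $U_l$. This shows that the integral of $\psi(Y_s,\hat U_l)$ is at most $e^{CcK+c\kappa_l/2}\|\psi\|_{L_2}$. The claim follows by duality.

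\vspace{0.5em}
\noindent\emph{Step 2 (second moments).}
For two children of $v$ set
\[
\Psi(w,w')=\E f_w(\Gamma x_v,\Gamma z_w)f_{w'}(\Gamma x_v,\Gamma z_{w'})=\inr{f_w,P_\rho f_{w'}},\qquad\rho=\inr{z_w,z_{w'}}.
\]
With $\tau=\sqrt{|\rho|}$ we have $\Psi(w,w')\le\|P_\tau f_w\|_{L_2}\|P_\tau f_{w'}\|_{L_2}$ and $1-\tau^2=\frac12\min_\pm|z_w\pm z_{w'}|^2$. Let $l(w,w')$ be the least $l\ge1$ for which $\min_\pm|z_w\pm z_{w'}|>\delta^{l+2}$ or $l=n$. By \eqref{eq:smooth},
\[
\Psi(w,w')\le\exp(C_1c\,\kappa_{l(w,w')}).
\]
By Lemma \ref{lem:geom}(ii), $\pi_v(w':\kappa_{l(w,w')}\ge t)\le4e^{-t/2}$ for $t>K$. So for $q=1/(4C_1c)>1$ we get $\sum_{w'}\pi_v(w')\Psi(w,w')^q\le e^{K/4}+4\le e^K$. By H\"older's inequality, every partition $\mathcal B$ of the children satisfies
\[
\Xi(\mathcal B):=\sum_{B\in\mathcal B}\frac1{\pi_v(B)}\sum_{w,w'\in B}\pi_v(w)\pi_v(w')\Psi(w,w')\le e^{K/q}\sum_{B\in\mathcal B}\pi_v(B)^{1-1/q}\le(e^K|\mathcal B|)^{1/q}.
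\]

For $1\le i\le n-2$ let $\mathcal B_i$ be the common refinement of the groupings in Lemma \ref{lem:geom}(iii) for $3\le l\le i+2$. In each cell $|z_w-z_{w'}|\le\delta^i$, and $\log|\mathcal B_i|\le5i\Lambda^{i+1}K$. For $i>n-2$ let $\mathcal B_i$ be the partition into singletons; then $\log\Xi(\mathcal B_i)\le C_1c\kappa_n\le C_1c\Lambda^iK$. In both cases, for $c$ small enough,
\begin{equation}\label{eq:Xi}
\log\Xi(\mathcal B_i)\le C_2c(2\Lambda)^iK\le\theta K\delta^{1-i}.
\end{equation}

\vspace{0.5em}
\noindent\emph{Step 3 (a contradiction).}
Suppose that, given $v_s=v$, the event in the lemma has mass $m>e^{-\theta K}$. The event is determined by $(w,Y_s,\hat U_n)$. Let $\tilde f_w$ be the restriction of $f_w/m$ to it. Then
\[
\varrho(y)=\sum_w\pi_v(w)\int\tilde f_w(y,\cdot)\,d\gamma
\]
is a probability density that vanishes at the holes for $v$.

Define $\Xi_i(y)$ like $\Xi(\mathcal B_i)$, but with $\tilde f_w$ in place of $f_w$ and conditionally on $\Gamma x_v=y$. By \eqref{eq:Xi}, $\int\Xi_i\,d\gamma\le\exp(3\theta K\delta^{1-i})$. Put $u=8\theta K$. The set on which $\Xi_i>\varrho^2\exp(u\delta^{1-i})$ has $\varrho\gamma$-measure at most
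\[
\exp(-u\delta^{1-i}/2)\int\sqrt{\Xi_i}\,d\gamma\le\exp(-\tfrac52\theta K\delta^{1-i}),
\]
and these bounds sum to less than $1/2$.

Let $y$ lie outside all these sets, with $\varrho(y)>0$. Apply Theorem \ref{thm:core} in $x_v^\perp$ to the functions $\tilde f_w(y,\cdot)/\varrho(y)$ and to the section of $E$ at $\Gamma x_v=y$. Condition (a) is Lemma \ref{lem:geom}(i), condition (b) holds by the choice of $y$, and the section has measure at least $e^{-u}$ because $y$ is not a hole. Integrating the conclusion over $y$,
\begin{equation}\label{eq:contr}
\sum_w\pi_v(w)\,\E\,\tilde f_w(\Gamma x_v,\Gamma z_w)1_E(\Gamma)\ge\tfrac12e^{-176\,\theta K}.
\end{equation}

On the other hand, $\tilde f_w(\Gamma x_v,\Gamma z_w)$ vanishes unless $\Gamma x_w=\alpha_w\Gamma x_v+\sigma_w\Gamma z_w$ is a hole for $w$, and
\[
\P(\Gamma\in E,\ \Gamma x_w\text{ is a hole for }w)\le e^{-\theta K_{s+1}}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:smooth} with $l=n$ and $\tau=1$, the left side of \eqref{eq:contr} is at most $\exp(\theta K+Cc\kappa_n-\theta K_{s+1}/2)$. We have $K\le\kappa_n\le K_{s+1}/\Lambda$ by \eqref{eq:jumps}. So if $Cc\le\theta$, this bound is at most $e^{-498\,\theta K}$, which contradicts \eqref{eq:contr}.
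\end{proof}

\subsection{Putting it all together}

Since $k_{j_0-2}=0$, the law of $Y_0$ is at most $\gamma$. The set $\mathcal H$ of holes for the root satisfies $(1-e^{-\theta K_0})\gamma(\mathcal H)\le\P(\Gamma\notin E)$, and therefore $\gamma(\mathcal H)\le\P(\Gamma\notin E)+e^{-\theta K_0}$. As $Y_{s_1}$ is always a hole, Lemma \ref{lem:step} gives
\[
p\le\gamma(\mathcal H)+\sum_{s<s_1}e^{-\theta K_s}\le\P(\Gamma A\cap S^{\eta_J}\neq\emptyset)+3e^{-\theta R_*}.
\]
Let $J\to\infty$. Since $\eta_J\to0$, $\Gamma A$ is compact and $S$ is closed, the events on the right decrease to $\{\Gamma A\cap S\ne\emptyset\}$. This proves Theorem \ref{thm:main}. \qed

\section{Proofs of Theorems \ref{thm:sep}, \ref{thm:sphere} and \ref{thm:general}}\label{sec:rest}

The first step of a flow is supplied by the following observation.

\begin{lemma}\label{lem:first}
A probability measure $\nu\le e^t\gamma$ has a coupling with $\gamma$ in which $|y-y'|\le\sqrt{12t}$ with probability at least $1-e^{-t}$.
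\end{lemma}

\begin{proof}
Let $a=\sqrt{12t}$. By \eqref{eq:sch} for orthogonal $x$ and $x'$, we have $\gamma(U)(1-\nu(U^a))\le e^{t-a^2/4}=e^{-2t}$. One of the two factors is at most $e^{-t}$, so $\gamma(U)\le\nu(U^a)+e^{-t}$ and Strassen's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
The $M$ points form a regular set with $R_j=\log M$ for $j\ge1$. If $\gamma(S)\ge e^{-t}$, apply Lemma \ref{lem:first} to $\nu=\gamma(\cdot\,|S)$. The paths $(y,y',y',\dots)$ form a flow into $S$ of mass at least $1-e^{-t}$ for the profile $(0,48t,48t,\dots)$. Take $t$ to be a small multiple of $\log M$ and use Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
(i) We may assume that $d\ge2$. If $S$ is $k$-spread, then $|Y_j-Y_{j-1}|\le3\cdot2^{-j}\sqrt k$ for $j\geq2$. Couple $Y_1$ with $\gamma$ by Lemma \ref{lem:first}. This gives a flow of mass at least $1-e^{-k}$ for the profile $(48kj)_{j\ge0}$. As the sphere is regular with $R_j\sim dj$, the claim follows from Theorem \ref{thm:main}.

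(ii) Lemma \ref{lem:upper}(ii) gives a flow of mass $1$ for the profile $(Cd(j+1))_{j\geq0}$. Take $Y=\lim_j y_j$ and $Y_j=y_{2j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We use a standard pigeonholing of local masses. Let $\mu$ be the uniform measure on $A$. The vector $(\lfloor-\log\mu(B(x,2^{-j}))\rfloor)_{j=1}^J$ takes at most $(1+\log|A|)^J\le e^{b-1}$ values. So it equals some $(a_j)_{j=1}^J$ on a set $A''$ with $\mu(A'')\ge e^{1-b}$. Put $a_j=0$ for $j\le0$ and $a_j=a_J$ for $j>J$. Let $j_0$ be the first index with $a_{j_0+1}-a_{j_0}\ge4b$, or $j_0=J$ if there is none. Then $a_{j_0}\le4bJ$ and $a_{j_0}-a_{j_0-2}\le8b$.

Comparing volumes, $\mathcal N(A'',2^{1-j_0})\le e^{a_{j_0}+1}$. Hence there is $x_0\in A''$ for which $A'=A''\cap B(x_0,2^{1-j_0})$ satisfies
\[
\mu(A')\ge e^{-a_{j_0}-b}\ge e^{-5bJ}.
\]
If $j_0=J$ then $A'$ is a point, which is regular with the zero profile. Otherwise let $\pi=\mu(\cdot\,|A')$, and set $R_j=0$ for $j\le j_0$ and $R_j=a_j-a_{j_0}-b\ge3b$ for $j>j_0$.

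The first condition in \eqref{eq:reg} is clear, and so is the second for $j\le j_0$. For $j>j_0$, the balls $B(x,2^{-j})$ with $x\in A'$ have $\mu$-measure at least $e^{-a_j-1}$. They lie in $B(x_0,2^{2-j_0})$, whose measure is at most $e^{-a_{j_0-2}}$. Therefore
\[
\log\mathcal N(A',2^{1-j})\le a_j+1-a_{j_0-2}\le R_j+9b+1\le5R_j,
\]
and $A'$ is regular.

Remove $A'$ from $A$ and repeat. The process ends after at most $1+e^{5bJ}\log|A|\le e^\ell$ steps. Claim (i) follows by applying Theorem \ref{thm:main} to each piece. For (ii), some piece hits $S$ with probability at least $e^{-2\ell}$, and Lemma \ref{lem:upper}(ii) applies to it.
\end{proof}

\appendix

\section{An application to the structure of marginals}\label{app}

The results of \cite{BM} bound the distance between the empirical marginals $\frac1N\sum_{i}\delta_{\inr{G_i,x}}$, $x\in A$, and the gaussian law. Theorem \ref{thm:main} also says which distributions occur.

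For $y\in\R^N$ let $\mu_y$ be the empirical distribution of its coordinates, and let $d_{BL}$ be the bounded Lipschitz distance. Let $A_N\subset S^{d_N-1}$ be regular sets with $d_N=O(N)$, whose profiles satisfy $R^{(N)}_j/N\to h_j$ for every $j$ and $R^{(N)}_*\to\infty$. Let $\mathcal F$ be the set of laws $\mu$ on $\R$ for which $\inf_{x\in A_N}d_{BL}(\mu_{\Gamma x},\mu)\to0$ in probability. Let $\mathcal M(h)$ be the set of limits of sequences of laws $(\mu_j)_{j\ge0}$ on $\R$ that satisfy
\[
\KL(\mu_j\|\gamma)\le h_j\quad\text{and}\quad\W_2(\mu_j,\mu_{j-1})\le2^{-j}\sqrt{h_j},
\]
where $\W_2$ is the quadratic Wasserstein distance.

\begin{theorem}
There are absolute constants $c',C'>0$ for which $\mathcal M(c'h)\subset\mathcal F\subset\mathcal M(C'h)$.
\end{theorem}

\begin{proof}
Let $c,C$ be as in Theorem \ref{thm:main}. Let $\mu\in\mathcal M(ch/2)$ and $\eta>0$, and fix $J$ with $d_{BL}(\mu_J,\mu)<\eta$. Glue optimal couplings of $\mu_0,\dots,\mu_J$. Take $N$ independent copies of the result as the coordinates of $(y_0,\dots,y_J)$, and set $y_j=y_J$ for $j>J$. By the law of large numbers, with probability tending to $1$ we have $d_{BL}(\mu_{y_J},\mu)\le2\eta$ and, for $j\le J$,
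\[
|y_j-y_{j-1}|\le2^{-j}\sqrt{cR_j^{(N)}},\qquad\sum_{i=1}^N\log\frac{d\mu_j}{d\gamma}(y_{j,i})\le cR^{(N)}_j .
\]
(When $h_j=0$ both left sides vanish.) Restricting to this event gives a $cR^{(N)}$-flow into $\{y:d_{BL}(\mu_y,\mu)\le2\eta\}$. By Theorem \ref{thm:main}, $\mu\in\mathcal F$.

Conversely, let $\mu\in\mathcal F$. There are $\eta_N\to0$ and $CR^{(N)}$-flows of mass $1-o(1)$ into $\{y:d_{BL}(\mu_y,\mu)\le\eta_N\}$. Normalize them, and let $\mu_{j,N}$ be the law of a uniformly chosen coordinate of $y_j$. By superadditivity and convexity of relative entropy, $\KL(\mu_{j,N}\|\gamma)\le Ch_j+o(1)$. Also $\W_2(\mu_{j,N},\mu_{j-1,N})\le2^{-j}\sqrt{Ch_j}+o(1)$. Since $R_j^{(N)}=O(Nj)$, we have $d_{BL}(\mu_{j,N},\mu)\le\eta_N+O(2^{-j}\sqrt{j+1})$ uniformly in $N$. Pass to weak limits along a diagonal subsequence. By lower semicontinuity, $\mu\in\mathcal M(Ch)$.
\end{proof}

For the sphere with $N/d\to\alpha$ we have $h_j\sim j/\alpha$. The outer bound of Montanari and Zhou \cite{MZ} says that, for every small $r>0$, a law in $\mathcal F$ is within $\W_2$-distance $r\sqrt{\log(C/r)/\alpha}$ of a law whose relative entropy is at most $\log(C/r)/\alpha$. Take dyadic values of $r$, and use Talagrand's inequality $\W_2^2\le2\KL$ for the first step. This shows that every law with that property belongs to $\mathcal M((C''j/\alpha)_{j\ge0})$. Their necessary condition is therefore sufficient once $\alpha$ is divided by an absolute constant.

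\end{document}
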